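\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{proposition}{Proposition}[section]

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\hg}{\hat{\mathfrak g}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\z}{\mathfrak z}
\newcommand{\cV}{\mathcal V}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\bV}{\mathbb V}
\newcommand{\bL}{\mathbb L}
\newcommand{\Lc}{\mathbf L}
\newcommand{\vac}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\hf}{\tfrac12}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hecke}{Hecke}

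\begin{document}

\title[The Coulomb branch of a quiver vertex algebra]{Free fermions, the critical level and the Coulomb branch of $T[U(N)]$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{vertex superalgebras, BRST reduction, Clifford algebra, critical level, Coulomb branch}

\begin{abstract}
We study the vertex superalgebra $\cV_N$ which Costello and Gaiotto attached to the quiver gauge theory $T[U(N)]$. We show that certain polynomial combinations of its odd generators are free fermions, and that their commutant is the simple affine vertex algebra of $\fsl_N$ at the critical level. This gives the conjectured hidden action of $GL_N$ on $\cV_N$ and its decomposition into Weyl modules. We also determine the category of $\cV_N$--modules and prove the conjecture of Costello, Creutzig and Gaiotto for this family: the self-extension algebra of the vacuum module is the coordinate ring of the Coulomb branch.
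\end{abstract}

\maketitle

\section{Introduction}

Vertex algebras defined by BRST reduction are easy to write down, but their modules are hard to determine. An important family of such algebras is attached to three-dimensional $\mathcal N=4$ gauge theories (cf. \cite{Ga}, \cite{CoG}). K. Costello, T. Creutzig and D. Gaiotto conjectured in \cite{CCG} that the self-extension algebra of the vacuum module is the algebra of functions on the Coulomb branch of the theory. For abelian gauge groups the module categories were studied in \cite{BCDN}, and closely related self-extension algebras were recently computed in \cite{CDS}. As far as we know, the conjecture has not been proved for any non-abelian gauge group.

The basic non-abelian example is the theory $T[U(N)]$, given by the quiver
$$(1)-(2)-\cdots-(N-1)-[N].$$
Its Coulomb branch is the nilpotent cone $\cN\subset\fsl_N$ (cf. \cite{BFN}). Its vertex superalgebra $\cV_N$ is a BRST reduction of free fields by $GL_1\times\cdots\times GL_{N-1}$. It contains $\gl_N$--currents, and these are fixed by an evident action of the torus $(\C^*)^N$. It was conjectured in \cite{Ga} and \cite{CoG} (see also \cite{CrG}) that this action extends to a second, hidden copy $GL(U)$ of $GL_N$, and that
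\begin{equation}\label{i1}
\cV_N\cong\bigoplus_\mu U_\mu\otimes\bV_\mu .
\end{equation}
Here $U_\mu$ runs over the irreducible $GL(U)$--modules and $\bV_\mu$ are the Weyl modules. For $N=2$ the gauge group is abelian, and the hidden symmetry is the outer automorphism group of $\mathfrak{psl}(2|2)$.

We prove both conjectures for $\cV_N$, for every $N\ge 2$. Our starting point is an idea of D. Adamovi\'c \cite{A}. By tensoring with a lattice vertex superalgebra, he related $\widehat{\fsl}_2$--modules of critical level to modules for a superalgebra whose odd generators act as Clifford generators modified by Laurent series. We apply this idea in the opposite direction and in higher rank. We find odd vectors $\Psi_a(u_k)$ in $\cV_N$ and show that the modified fields
$$\phi_a(z)=\sum_{k=1}^N z^{k-1}\,Y(\Psi_a(u_k),z)\qquad(1\le a\le N),$$
together with their duals, satisfy the Clifford relations. Their commutant turns out to be the simple vertex algebra $\Lc$ of $\fsl_N$ at the critical level. More precisely,
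\begin{equation}\label{i2}
\cV_N\otimes\C[t]\cong \Lc\otimes F_N\otimes\C[t],
\end{equation}
where $F_N$ is the Clifford vertex superalgebra. A relation of this kind is suggested by the limits of the coset construction considered in \cite{CrG}, \cite{FeG} and \cite[Section 5.8]{FL}. Our proof does not use these limits.

It follows from (\ref{i2}) that $\cV_N$ and $\Lc$ have equivalent categories of modules. The second category is known by the localization theorem of S. Raskin and D. Yang \cite{RY}. Combining this with a theorem of \cite{ABG}, we get
$$\Ext^\bullet_{\cV_N}(\cV_N,\cV_N)\cong\C[\cN].$$
This is an isomorphism of graded algebras; we do not consider Poisson brackets. The conjecture of \cite{CCG} for general gauge theories remains open.

Sections \ref{s2} and \ref{s3} contain preliminaries, and $\cV_N$ is defined in Section \ref{s4}. In Section \ref{s5} we prove (\ref{i2}). In Section \ref{s6} we deduce that $\cV_N$ is simple and lies in cohomological degree zero, and we construct the hidden symmetry. The decomposition (\ref{i1}) is proved in Section \ref{s7}. In Section \ref{s8} we describe the modules and compute the self-extensions.

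\section{Affine vertex algebras for $\gl_N$}\label{s2}

We refer to \cite{K} and \cite{LL} for the theory of vertex superalgebras. We write $Y(a,z)=\sum a_{(m)}z^{-m-1}$ and denote the translation operator by $\partial$. A commutative algebra with a derivation $\partial$ is a vertex algebra with $Y(f,z)=e^{z\partial}f$. All modules are weak modules, and we do not require them to be graded by parity.

Let $\g=\gl_N$, and define invariant forms
$$\kappa_c(x,y)=-N\tr(xy)+\tr x\,\tr y,\qquad \kappa_\pm(x,y)=\kappa_c(x,y)\pm\tr(xy).$$
The form $\kappa_c$ is the critical level. Currents of level $\kappa$ satisfy $[x_\lambda y]=[x,y]+\lambda\kappa(x,y)$. Let $\hg_{\ge0}$ be the span of the modes $x_{(m)}$ with $m\ge0$. A vector is called \emph{primary} if it is killed by all $x_{(m)}$ with $m>0$.

Let $P_+\subset\Z^N$ be the set of dominant weights. We call $|\mu|=\sum\mu_a$ the \emph{charge} of $\mu$. For currents $E_{ab}$ of level $\kappa_\pm$ the Sugawara vector is
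$$\omega^\pm=\pm\hf\sum_{a,b}(E_{ab})_{(-1)}E_{ba}.$$
On primary vectors which span a $\g$--module of highest weight $\mu$, the operator $\omega^\pm_{(1)}$ acts by $\pm h_\mu$, where $h_\mu=\hf(\mu,\mu+2\rho)$.

We shall use the following elementary facts. Both $h_\mu$ and $(\mu,\rho)$ are strictly increasing for the dominance order on $P_+$. The dominant weights of a given charge have a least element, which we call \emph{minuscule}, and the minuscule weights generate the monoid $P_+$. A nonzero dominant weight of charge zero dominates the highest root $\theta$. The values of $h_\mu$ on $\C^N$, on $\bigwedge^2\C^N$ and on the adjoint module are $N/2$, $N-1$ and $N$. Dual modules have the same value.

Let $\bV_\mu$ be the Weyl module of level $\kappa_+$, and let $\bL_\mu$ be its irreducible quotient. The module $\bV_0$ is the tensor product of a non-degenerate Heisenberg vertex algebra and the universal affine vertex algebra of $\fsl_N$ at level $1-N$. The latter is simple by \cite[Theorem 0.2.1]{GK}. Hence $\bV_0=\bL_0$.

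Now let $V$ be the universal affine vertex algebra of level $\kappa_c$, with currents $J_{ab}$. By the Feigin--Frenkel theorem (cf. \cite{F}), its center $\z=V^{\hg_{\ge0}}$ is freely generated, as a differential algebra, by elements of degrees $1,\dots,N$. Let $\z_+$ be its part of positive degree, and set
$$\Lc=V/\z_+V.$$
Since $\sum J_{aa}\in\z_+$, the algebra $\Lc$ is generated by $\fsl_N$--currents of level $-N$. We call a module \emph{integrable} if the action of the non-negative modes of $\fsl_N$ integrates to the group $SL_N(\C[[s]])$. The next result is a consequence of \cite[Theorem 6.3]{FG1}, which identifies integrable modules with regular central character with modules for the center.

\begin{theorem}\label{FG}
The vertex algebra $\Lc$ is simple, and $\ch\Lc=\ch V/\ch\z$. Every integrable $\Lc$--module $M$ is isomorphic to $\Lc\otimes M^{\hg_{\ge0}}$.
\end{theorem}

\section{Clifford and Weyl vertex superalgebras}\label{s3}

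The Clifford vertex superalgebra $F_N$ is generated by odd vectors $\phi_a,\phi^*_a$ $(1\le a\le N)$ of weight $\hf$. The only nonzero brackets of generators are given by $[\phi_a{}_\lambda\phi_b^*]=\delta_{ab}$. This algebra is simple and isomorphic to the lattice vertex superalgebra of $\Z^N$. The vectors $\phi_a\phi_b^*$ are currents of level $\tr(xy)$. Thus $V\otimes F_N$ contains the currents $J_{ab}+\phi_a\phi_b^*$ of level $\kappa_+$.

The following lemma is standard (cf. \cite{GS}, \cite[Section 3.6]{K}).

\begin{lemma}\label{split}
Every $F_N$--module $M$ is isomorphic to $F_N\otimes M^{vac}$, where $M^{vac}$ is the common kernel of the non-negative modes of all $\phi_a,\phi_a^*$. A vertex superalgebra containing $F_N$ is the tensor product of $F_N$ and its commutant.
\end{lemma}

Our characters record the degree by $q$ and the weight for $\g$. Let $\chi_\mu$ be the irreducible character of $GL_N$ with highest weight $\mu$, and let $s_\mu(q)=\chi_\mu(q^\rho)$. We grade $\bV_\mu$ by $\omega^+_{(1)}$.

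\begin{proposition}\label{char}
We have $\ch(\Lc\otimes F_N)=\sum_{\mu\in P_+}s_\mu(q)\ch\bV_\mu$.
\end{proposition}
{\em Proof.} Set $\varphi=\prod_{m\ge1}(1-q^m)$. In $\ch F_N$ the weight $\lambda\in\Z^N$ has coefficient $q^{(\lambda,\lambda)/2}\varphi^{-N}$. By the Weyl character and denominator formulae, the coefficient of $\chi_\mu$ in $\ch F_N$ is
$$\varphi^{-N}\sum_{w\in S_N}\mathrm{sgn}(w)\,q^{\|w(\mu+\rho)-\rho\|^2/2}
=\varphi^{-N}q^{(\mu,\mu)/2}\prod_{\alpha>0}(1-q^{(\mu+\rho,\alpha)}).$$
Since $\ch\z=\varphi^{-N}\prod_{\alpha>0}(1-q^{(\rho,\alpha)})$, this equals $q^{h_\mu}s_\mu(q)\ch\z$. Now use Theorem \ref{FG} and $\ch\bV_\mu=q^{h_\mu}\chi_\mu\ch V$. \qed

\vskip 3mm

For $k\ge1$ let $X_k$ be the free field algebra generated by the even entries of a $k\times(k-1)$ matrix $\beta$ and a $(k-1)\times k$ matrix $\gamma$, and by two odd vectors $\psi,\psi^*$. The brackets are
$$[\beta_{ai}{}_\lambda\gamma_{jb}]=\delta_{ab}\delta_{ij},\qquad[\psi_\lambda\psi^*]=1.$$
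Let $\omega_{X_k}$ be the conformal vector for which all generators have weight $\hf$. Define
$$E^+_{ab}=-(\beta\gamma)_{ab}+\delta_{ab}\psi\psi^*,\qquad E^-_{ij}=(\gamma\beta)_{ij}-\delta_{ij}\psi\psi^*.$$
By Wick's theorem, $E^+$ are $\gl_k$--currents of level $\kappa_+$ and $E^-$ are $\gl_{k-1}$--currents of level $\kappa_-$, and the two families commute. Under $GL_k\times GL_{k-1}$ the matrix $\beta$ spans $\C^k\otimes(\C^{k-1})^*$ and $\psi$ spans $\det_k\otimes\det_{k-1}^{-1}$. The generators $\gamma$ and $\psi^*$ span the dual modules.

\begin{lemma}\label{confemb}
The Sugawara vectors of $E^+$ and $E^-$ satisfy $\omega^++\omega^-=\omega_{X_k}$.
\end{lemma}
{\em Proof.} The quartic parts of $2\omega^+$ and $-2\omega^-$ are both equal to
$$\tr(\beta\gamma\beta\gamma)-2\psi\psi^*\tr(\beta\gamma).$$
So $\omega'=\omega_{X_k}-\omega^+-\omega^-$ is a linear combination of
$$\tr(\partial\beta\,\gamma),\quad\tr(\beta\,\partial\gamma),\quad\partial\psi\,\psi^*,\quad\psi\,\partial\psi^*.$$
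The first mode of each of these vectors is nonzero on exactly one of $\gamma,\beta,\psi^*,\psi$, respectively. On the other hand, all generators are primary, and $\omega'_{(1)}$ acts on each of them by $\hf-\frac k2+\frac{k-1}2=0$. Hence $\omega'=0$. \qed

\section{The vertex superalgebra $\cV_N$}\label{s4}

From now on $N\ge2$. Let $X=X_1\otimes\cdots\otimes X_N$, and denote the generators of $X_k$ by $\beta_k,\gamma_k,\psi_k,\psi_k^*$. For $k<N$ the Lie algebra $\gl_k$ acts on $X_k$ by currents $I^+$ of level $\kappa_+$, and on $X_{k+1}$ by currents $I^-$ of level $\kappa_-$. The sum $I=I^++I^-$ has level $2\kappa_c$, which is minus the Killing form. Therefore the BRST reduction by $\mathfrak k=\gl_1\oplus\cdots\oplus\gl_{N-1}$ is defined (cf. \cite{FGZ}). The remaining $\gl_N$--currents in $X_N$ will be denoted by $E_{ab}$.

Let $x_\alpha$ and $x^\alpha$ be dual bases of $\mathfrak k$ for the trace form. The ghosts are odd vectors $b(x)$ and $c^\alpha$ of weights $1$ and $0$, with $[b(x_\alpha)_\lambda c^\beta]=\delta_{\alpha\beta}$. Their conformal vector is $\omega_{gh}=\sum\partial c^\alpha\,b(x_\alpha)$. The BRST differential $d$ is an odd derivation, and it satisfies
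$$d\,b(x)=I(x)+\sum_\alpha b([x,x_\alpha])c^\alpha,\qquad
d\,v=\sum_{\alpha}\sum_{m\ge0}\frac{\partial^mc^\alpha}{m!}\,I(x_\alpha)_{(m)}v\quad(v\in X).$$
The relative complex $C$ is the space of $\mathfrak k$--invariants in the algebra generated by $X$, $b(x)$ and $\partial c^\alpha$. Following \cite{CoG}, we define
$$\cV_N=H^\bullet(C,d).$$
We take the cohomology in all degrees. The torus $(\C^*)^N$ acts on $\cV_N$ by rescaling $\psi_k$ and, inversely, $\psi_k^*$.

Let $U$ be an $N$--dimensional vector space with basis $u_1,\dots,u_N$ and dual basis $u_k^*$. We shall need only two properties of $\cV=\cV_N$.

\begin{itemize}
\item[(H1)] $\cV$ contains currents $E_{ab}$ of level $\kappa_+$ whose Sugawara vector $\omega$ is a conformal vector of $\cV$. The weight spaces $\cV_\Delta$, $\Delta\in\hf\Z_{\ge0}$, span $\cV$ and are finite-dimensional $GL_N$--modules, and $\cV_0=\C\vac\ne0$.
\item[(H2)] There are odd primary vectors $\Psi_a(u)$ and $\Psi_a^*(u^*)$, linear in $u\in U$ and $u^*\in U^*$, which transform in the index $a$ as $\C^N$ and $(\C^N)^*$, and
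$$\Psi_a(u)_{(N-1)}\Psi_b^*(u^*)=\delta_{ab}\la u,u^*\ra\vac .$$
\end{itemize}

\begin{proposition}\label{H}
The vertex superalgebra $\cV_N$ satisfies (H1) and (H2).
\end{proposition}
{\em Proof.} The weight spaces of $C$ are finite-dimensional, its weights lie in $\hf\Z_{\ge0}$, and its weight zero part is $\C\vac$. Set $A=I^+-I^-$. Then
$$dA(x)=\sum_\alpha\big(A([x_\alpha,x])c^\alpha+2\tr(x_\alpha x)\,\partial c^\alpha\big).$$
We apply $d$ to $\eta=\hf\sum A(x_\alpha)b(x^\alpha)\in C$, as in the gauged WZW model (cf. \cite{KS}). The terms containing $A$, $b$ and $c$ cancel by invariance of the trace form. What remains is
$$d\eta=\hf\sum_\alpha\big(I^+(x_\alpha)I^+(x^\alpha)-I^-(x_\alpha)I^-(x^\alpha)\big)+\omega_{gh}.$$
By Lemma \ref{confemb} this equals $\sum_k\omega_{X_k}+\omega_{gh}-\omega$. So the conformal vector of $C$ is cohomologous to $\omega$, and (H1) holds.

Let $\mathbf m(\gamma_k)$ be the column of signed maximal minors of $\gamma_k$, and let $\mathbf m(\beta_k)$ be the row of signed maximal minors of $\beta_k$. For $k=1$ both are equal to $1$. Define a column and a row of length $N$ by
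\begin{align*}
\Psi(u_k)&=\beta_N\beta_{N-1}\cdots\beta_{k+1}\,\mathbf m(\gamma_k)\,\psi_k,\\
\Psi^*(u_k^*)&=\psi_k^*\,\mathbf m(\beta_k)\,\gamma_{k+1}\cdots\gamma_{N-1}\gamma_N .
\end{align*}
Their entries are odd, $\mathfrak k$--invariant and of weight $N/2$, and they transform under $GL_N$ as required. No monomial in them contains a derivative or a pair of conjugate generators. Hence they are killed by the positive modes of all currents, and in particular they are cocycles.

The vector $\Psi_a(u_k)_{(N-1)}\Psi_b^*(u_l^*)$ has weight zero. It vanishes for $k\ne l$ because of the torus action. For $k=l$ it equals $c_k\delta_{ab}\vac$ by $GL_N$--invariance. The entry $\Psi_a(u_k)$ is a nonzero real polynomial, homogeneous in each matrix. The entry $\Psi_a^*(u_k^*)$ is the same polynomial in the conjugate generators. So the complete contraction $c_k$ is, up to sign, a sum of positive numbers. After dividing $\Psi^*(u_k^*)$ by $c_k$ we get (H2). \qed

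\section{Free fermions and the critical level}\label{s5}

In this section $\cV$ is any vertex superalgebra satisfying (H1) and (H2). We write $L(m)=\omega_{(m+1)}$. A vector killed by $\hg_{\ge0}$ is killed by $L(0)$, so
\begin{equation}\label{inv}
\cV^{\hg_{\ge0}}=\C\vac .
\end{equation}
The vectors in (H2) have weight $N/2$.

\begin{lemma}\label{ope}
We have:
\begin{itemize}
\item[(1)] $\Psi_a(u)_{(m)}\Psi_b(u')=0$ for $m\ge1$, and $\Psi_a(u)_{(0)}\Psi_b(u)=0$. The same holds for $\Psi^*$.
\item[(2)] For $m\ge0$ there are vectors $T^m_{ab}$, independent of $u$ and $u^*$, such that
$$\Psi_a(u)_{(m)}\Psi_b^*(u^*)=\la u,u^*\ra\,T^m_{ab}.$$
Moreover, $T_{ab}^{N-1}=\delta_{ab}\vac$ and $T^m_{ab}=0$ for $m\ge N$.
\end{itemize}
\end{lemma}
{\em Proof.} (1) The vectors of charge $2$ form a $\hg$--submodule, and its lowest weight space consists of primary vectors. By Section \ref{s2}, all its weights are at least $N-1$, and its part of weight $N-1$ is a multiple of $\bigwedge^2\C^N$. The vector $\Psi_a(u)_{(m)}\Psi_b(u')$ has weight $N-1-m$. So it vanishes for $m\ge1$, and for $m=0$ it is antisymmetric in $a,b$. For $u=u'$ it is also symmetric in $a,b$, by skew-symmetry for odd vectors. Hence it is zero. The case of $\Psi^*$ is the same.

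(2) Let $\tau=\sum_iv_i\otimes v_i^*\in U\otimes U^*$ have trace zero, and set
$$\tau^m_{ab}=\sum_i\Psi_a(v_i)_{(m)}\Psi_b^*(v_i^*).$$
It suffices to show that $\tau^m_{ab}=0$ for $m\ge0$. For $m\ge N-1$ this follows from (H1) and (H2). We continue by descending induction on $m$. Since $\Psi$ and $\Psi^*$ are primary, $x_{(r)}\tau^m_{ab}$ is a combination of the vectors $\tau^{m+r}_{a'b}$ when $r>0$. Thus $\tau_{ab}^m$ is primary, of charge zero, and its weight lies between $1$ and $N-1$. No $h_\mu$ with $|\mu|=0$ lies in this range, so $\tau^m_{ab}=0$. \qed

\vskip 3mm

Let $\fsl_2$ act irreducibly on $U$ by
$$l_{-1}u_k=k\,u_{k+1},\qquad l_0u_k=\big(k-\tfrac{N+1}2\big)u_k,\qquad l_1u_k=(k-N-1)u_{k-1},$$
where $u_0=u_{N+1}=0$. Then $[l_m,l_n]=(m-n)l_{m+n}$ and
\begin{equation}\label{curve}
e^{zl_{-1}}u_1=\sum_{k=1}^Nz^{k-1}u_k .
\end{equation}
Let $\cR$ be the algebra of regular functions of $g\in GL(U)$. The $l_m$ act on $\cR$ by left invariant vector fields, and this action is locally finite. We consider $\cR$ as a commutative vertex algebra with $\partial=l_{-1}$. So $Y(f,z)$ is multiplication by $f(ge^{zl_{-1}})$. Define the following vectors in $\cV\otimes\cR$:
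$$\phi_a=\Psi_a(gu_1),\qquad\phi_a^*=\Psi^*_a(u_N^*\circ g^{-1}).$$

\begin{proposition}\label{ferm}
The vectors $\phi_a,\phi_a^*$ generate a copy of $F_N$. The vectors $J_{ab}=E_{ab}-\phi_a\phi_b^*$ commute with it, and they are currents of level $\kappa_c$.
\end{proposition}
{\em Proof.} We have
$$Y(\phi_a,z)\phi_b^*=Y\big(\Psi_a(ge^{zl_{-1}}u_1),z\big)\Psi_b^*(u_N^*\circ g^{-1}).$$
By (\ref{curve}), the pairing of the two arguments is $z^{N-1}$. By Lemma \ref{ope}(2), the singular part is therefore that of $z^{N-1}\sum_{m\ge0}T^m_{ab}z^{-m-1}$, which is $\delta_{ab}z^{-1}$.

By Lemma \ref{ope}(1), $Y(\phi_a,z)\phi_b$ has at most a simple pole. Its residue is $\Psi_a(u)_{(0)}\Psi_b(u)$ evaluated at $u=gu_1$, which is zero. The same applies to $\phi^*$. This proves the first assertion.

The currents $E_{ab}$ and $\phi_a\phi_b^*$ have the same brackets with all $\phi_c$ and $\phi_c^*$. So their difference commutes with $F_N$, and its level is $\kappa_+-\tr=\kappa_c$. \qed

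\vskip 3mm

Thus we have a homomorphism $\Theta_0:V\otimes F_N\to\cV\otimes\cR$ which sends $J_{ab}+\phi_a\phi_b^*$ to $E_{ab}$.

\begin{lemma}\label{center}
We have $\Theta_0(\z_+)=0$.
\end{lemma}
{\em Proof.} On $V\otimes F_N$ we have the usual M\"obius operators $D_{-1}=\partial$, $D_0$, $D_1$. They preserve $\z$, and $D_0$ is the degree. On $\cV\otimes\cR$ we set $D_m=L(m)+l_m$. In both algebras $D_0\vac=D_1\vac=0$, and every vector $v$ with $D_1v=0$ and $D_0v=\Delta v$ satisfies
$$[D_0,v_{(m)}]=(\Delta-m-1)v_{(m)},\qquad[D_1,v_{(m)}]=(2\Delta-m-2)v_{(m+1)}.$$
The functions $gu_1$ and $u_N^*\circ g^{-1}$ are killed by $l_1$ and have $l_0$--eigenvalue $-\frac{N-1}2$. So in both algebras $\phi_a$ and $\phi_a^*$ are such vectors with $\Delta=\hf$, and the currents of level $\kappa_+$ are such vectors with $\Delta=1$. These generate $V\otimes F_N$. Hence $\Theta_0$ commutes with $D_0$ and $D_1$.

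Let $S\in\z$ have degree $n\ge1$. By (\ref{inv}) we have $\Theta_0(S)\in\cR$. If $n=1$, then $D_1S=0$. If $n>1$, then $\Theta_0(D_1S)=0$ by induction on $n$. In both cases
$$l_1\Theta_0(S)=0,\qquad l_0\Theta_0(S)=n\,\Theta_0(S).$$
In a locally finite $\fsl_2$--module, $l_0$ has no positive eigenvalue on the kernel of $l_1$. Therefore $\Theta_0(S)=0$. \qed

\vskip 3mm

Let $\C[t]$ be the commutative vertex algebra with $\partial=\partial_t$, and write $\cV[t]=\cV\otimes\C[t]$. The substitution $g=e^{tl_{-1}}$ is a homomorphism $\cR\to\C[t]$ of vertex algebras. It gives
\begin{equation}\label{phi}
\phi_a=\sum_{k=1}^Nt^{k-1}\Psi_a(u_k),\qquad
\phi_a^*=\sum_{k=1}^N\binom{N-1}{k-1}(-t)^{N-k}\Psi^*_a(u_k^*).
\end{equation}By Lemma \ref{center} we obtain a $\C[t]$--linear homomorphism of vertex superalgebras
$$\Theta:\Lc\otimes F_N\otimes\C[t]\longrightarrow\cV[t].$$

\begin{theorem}\label{main}
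The homomorphism $\Theta$ is an isomorphism.
\end{theorem}
{\em Proof.} By Lemma \ref{split} we have $\cV[t]=F_N\otimes\mathcal K$, where $\mathcal K$ is the commutant of $F_N$. It contains $\C[t]$ and the currents $J_{ab}$, and it is an $\Lc$--module. The non-negative modes of $J_{ab}$ and $E_{ab}$ coincide on $\mathcal K$. By (H1), $\mathcal K$ is therefore integrable, and (\ref{inv}) gives $\mathcal K^{\hg_{\ge0}}=\C[t]$. Now Theorem \ref{FG} shows that $\mathcal K\cong\Lc\otimes\C[t]$. \qed

\section{Simplicity and hidden symmetry}\label{s6}

\begin{theorem}\label{unique}
Assume that $\cV$ satisfies (H1) and (H2).
\begin{itemize}
\item[(1)] $\cV$ is simple, and it is generated by the vectors $E_{ab}$, $\Psi_a(u)$ and $\Psi_a^*(u^*)$.
\item[(2)] If $\cV'$ also satisfies (H1) and (H2), then there is a unique isomorphism $\cV\to\cV'$ which preserves these generators.
\end{itemize}
\end{theorem}
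{\em Proof.} (1) By Theorem \ref{main}, $\cV[t]$ is generated by $t$, $E_{ab}$, $\phi_a$ and $\phi_a^*$. This gives the assertion on generators. Let $\mathcal I\ne0$ be an ideal of $\cV$. The algebra $\Lc\otimes F_N$ is an irreducible module over itself, with only scalar endomorphisms. Hence $\mathcal I[t]=\Lc\otimes F_N\otimes\mathcal I'$ for a nonzero subspace $\mathcal I'\subset\C[t]$. So $\mathcal I[t]$ meets $\C[t]$, and $\vac\in\mathcal I$.

(2) The isomorphism $\sigma=\Theta'\circ\Theta^{-1}:\cV[t]\to\cV'[t]$ is $\C[t]$--linear and preserves $E_{ab}$, $\phi_a$ and $\phi_a^*$. In particular it preserves $\omega$, so it commutes with $\partial-L(-1)=\partial_t$. Taking kernels, we see that $\sigma(\cV)=\cV'$. Comparing the coefficients in (\ref{phi}), we see that $\sigma$ preserves all $\Psi_a(u_k)$ and $\Psi_a^*(u_k^*)$. Uniqueness follows from (1). \qed

\begin{corollary}\label{hidden}
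The vertex superalgebra $\cV_N$ is simple, and $H^i(C,d)=0$ for $i\ne0$. The group $GL(U)$ acts on $\cV_N$ by automorphisms, with
$$gE_{ab}=E_{ab},\qquad g\Psi_a(u)=\Psi_a(gu),\qquad g\Psi_a^*(u^*)=\Psi_a^*(u^*\circ g^{-1}).$$
This action extends the action of the torus $(\C^*)^N$.
\end{corollary}
{\em Proof.} The generators have cohomological degree zero, which gives the vanishing. For $g\in GL(U)$, the vectors $\Psi_a(gu)$ and $\Psi_a^*(u^*\circ g^{-1})$ again satisfy (H2). So Theorem \ref{unique}(2) provides the required automorphism. The group law and the last assertion can be checked on generators. \qed

\section{Decomposition into Weyl modules}\label{s7}

Let $U_\nu$ be the irreducible $GL(U)$--module with highest weight $\nu\in P_+$. The operator $l_0\in\gl(U)$ has character $s_\nu(q)$ on $U_\nu$, and its largest eigenvalue is $(\nu,\rho)$. By Corollary \ref{hidden} we can write
$$\cV_N=\bigoplus_{\nu\in P_+}U_\nu\otimes M_\nu ,$$
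where the $M_\nu$ are $\hg$--modules. The centers of $GL(U)$ and $GL_N$ act in the same way on the generators, so $M_\nu$ has charge $|\nu|$. Let $C_\mu$ be the finite-dimensional $GL(U)$--module which contains $U_\nu$ with multiplicity $[M_\nu:\bL_\mu]$.

\begin{lemma}\label{mult}
For every $\mu\in P_+$ we have
\begin{equation}\label{count}
\tr_{C_\mu}q^{l_0}=\sum_{\lambda\in P_+}[\bV_\lambda:\bL_\mu]\,s_\lambda(q).
\end{equation}
If $\mu$ is minuscule or $\mu=\theta$, then $C_\mu\cong U_\mu$.
\end{lemma}
{\em Proof.} Grade $\cV_N[t]$ by $L(0)+l_0-t\partial_t$. By (\ref{phi}), the vectors $\phi_a$ and $\phi_a^*$ have degree $\hf$, so $\Theta$ is homogeneous. Setting $t=0$, we see that $\cV_N$, graded by $L(0)+l_0$, has the same character as $\Lc\otimes F_N$. By Proposition \ref{char}, this is also the character of $\bigoplus U_\lambda\otimes\bV_\lambda$. The character determines the graded composition multiplicities, and (\ref{count}) follows.

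A term with $\lambda\ne\mu$ can contribute only if $|\lambda|=|\mu|$ and $h_\lambda<h_\mu$. There is no such $\lambda$ when $\mu$ is minuscule. For $\mu=\theta$ the only one is $\lambda=0$, and $\bV_0$ is irreducible. So in both cases the right hand side of (\ref{count}) is $s_\mu(q)$. Then $C_\mu$ contains some $U_\nu$ with $|\nu|=|\mu|$ and $(\nu,\rho)=(\mu,\rho)$. By Section \ref{s2} this forces $\nu=\mu$. Since $\dim C_\mu=\dim U_\mu$, the lemma follows. \qed

\begin{lemma}\label{orbifold}
The invariant subalgebra $M_0$ is generated by the currents, so $M_0=\bV_0$.
\end{lemma}
{\em Proof.} Let $\bV_0\subset M_0$ be the subalgebra generated by the currents. We first show that it contains all vectors
$$R^m_{ab}=\sum_k\Psi_a(u_k)_{(m)}\Psi_b^*(u_k^*)\qquad(m\in\Z).$$
Otherwise, take the largest $m$ for which this fails. The images of the $R^m_{ab}$ in $M_0/\bV_0$ are then primary, and they span a nonzero quotient of $\C^N\otimes(\C^N)^*$. So $\bL_0$ or $\bL_\theta$ is a composition factor of $M_0/\bV_0$. This contradicts $C_0\cong U_0$ and $C_\theta\cong U_\theta$.

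Now consider products of fields $Y(E_{ab},z)$, $Y(\Psi_a(u_k),z)$ and $Y(\Psi_b^*(u_k^*),z)$ in independent variables, applied to $\vac$, with the indices $k$ contracted in pairs. By Theorem \ref{unique}(1) and the first fundamental theorem for $GL(U)$, their coefficients span $M_0$. Evaluate such a product on a homogeneous linear functional which vanishes on $\bV_0$. The result is an expansion of a rational function. By locality and associativity, the same function can be expanded, up to sign, with each contracted pair replaced by the series $\sum_mR^m_{ab}\,z^{-m-1}$. This expansion involves only vectors of $\bV_0$, so the function is zero. Hence $M_0=\bV_0$. \qed

\begin{theorem}\label{decomp}
As a module for $GL(U)\times\hg$, we have $\cV_N\cong\bigoplus_{\mu\in P_+}U_\mu\otimes\bV_\mu$.
\end{theorem}
{\em Proof.} Since $\cV_N$ is simple, the $M_\nu$ are nonzero, irreducible and pairwise non-isomorphic $M_0$--modules. This is the theorem of \cite{DLM}, whose proof is unchanged for superalgebras. By Lemma \ref{orbifold} we thus have $M_\nu\cong\bL_{\mu(\nu)}$ for an injective map $\nu\mapsto\mu(\nu)$. By Lemma \ref{mult}, $\mu(\nu)=\nu$ for minuscule $\nu$.

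Let $\mathcal T_\nu\subset\cV_N$ be the tensor product of the highest weight line of $U_\nu$ and the top level of $M_\nu$. Since $\cV_N$ is simple, $Y(v,z)v'\ne0$ for nonzero $v,v'$ (cf. \cite[Proposition 11.9]{DL}). Take the largest $m$ with $(\mathcal T_\nu)_{(m)}\mathcal T_{\nu'}\ne0$. This space consists of primary vectors which have highest weight $\nu+\nu'$ for $GL(U)$, so it lies in $\mathcal T_{\nu+\nu'}$. As a $\g$--module it is a quotient of $\mathcal T_\nu\otimes\mathcal T_{\nu'}$. Therefore $\mu(\nu+\nu')\le\mu(\nu)+\mu(\nu')$.

The minuscule weights generate $P_+$, so $\mu(\nu)\le\nu$ for all $\nu$. Only finitely many dominant weights lie below a given one. Injectivity now gives $\mu(\nu)=\nu$. Thus $C_\mu\cong U_\mu$ for all $\mu$, and (\ref{count}) shows that $[\bV_\lambda:\bL_\mu]=0$ for $\lambda\ne\mu$. Hence $M_\nu\cong\bL_\nu=\bV_\nu$. \qed

\begin{remark}
A decomposition of this form characterizes the affine Feigin--Tipunin algebra $\mathrm{FT}[\gl_N,1]$ discussed in \cite{CDS}. Theorem \ref{decomp} realizes it by free fields and BRST reduction.
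\end{remark}

\section{Modules and the Coulomb branch}\label{s8}

Let $\cV_N\text{-mod}$ and $\Lc\text{-mod}$ be the abelian categories of all weak modules. The objects of $\Lc\text{-mod}$ are the smooth $\widehat{\fsl}_N$--modules of critical level on which the fields of $\z_+$ vanish.

\begin{theorem}\label{equiv}
The functor $M\mapsto M\otimes F_N$ defines an equivalence
$$\Lc\text{\rm-mod}\simeq\cV_N\text{\rm-mod}$$
which sends $\Lc$ to $\cV_N$.
\end{theorem}
{\em Proof.} Let $\mathcal B$ be a vertex superalgebra. A $\mathcal B$--module becomes a $\mathcal B[t]$--module by the rule $Y(v\otimes f,z)=f(z)Y(v,z)$. This identifies $\mathcal B$--modules with those $\mathcal B[t]$--modules on which $Y(t,z)=z$. The vacuum module corresponds to $\mathcal B[t]/t\mathcal B[t]$.

The isomorphism $\Theta$ is $\C[t]$--linear. So it identifies $\cV_N$--modules with $\Lc\otimes F_N$--modules, and it matches the vacuum modules. By Lemma \ref{split}, the functors $M\mapsto M\otimes F_N$ and $M'\mapsto(M')^{vac}$ are mutually inverse equivalences between $\Lc$--modules and $\Lc\otimes F_N$--modules. \qed

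\begin{corollary}
Every integrable $\cV_N$--module is a direct sum of copies of $\cV_N$. In particular, $\cV_N$ is the only irreducible ordinary module.
\end{corollary}
{\em Proof.} The non-negative modes of $J_{ab}$ and $E_{ab}$ coincide on $M^{vac}$. So $M^{vac}$ is integrable if $M$ is, and Theorem \ref{FG} applies. \qed

\vskip 3mm

The higher self-extensions of $\cV_N$ therefore come from modules which are not ordinary. To compute them we recall two results.

Let $\Gr$ be the affine Grassmannian of $SL_N$, and let $\delta$ be the delta $D$--module at its base point. For a representation $Z$ of $PGL_N$, let $\mathcal S_Z$ be the corresponding $D$--module under the geometric Satake equivalence. Let $\Hecke(\Gr)$ be the abelian category of $D$--modules $\mathcal F$ on $\Gr$ with isomorphisms $\mathcal F\star\mathcal S_Z\cong Z\otimes\mathcal F$ which are functorial in $Z$ and compatible with tensor products (cf. \cite{FG2}). Its objects are the modules for the convolution algebra
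$$\cA=\bigoplus_{Z\ \mathrm{irreducible}}\mathcal S_Z\otimes Z^* .$$

\begin{theorem}[\cite{RY}]\label{RY}
There is an equivalence $\Hecke(\Gr)\simeq\Lc\text{\rm-mod}$ which sends $\cA$ to $\Lc$.
\end{theorem}

This was conjectured in \cite{FG2}. The main theorem of \cite{RY} is a $t$--exact equivalence over the scheme of all regular opers. It is linear over the Feigin--Frenkel center, and it sends the object induced from $\delta$ to the universal vacuum module. Theorem \ref{RY} is its restriction to the objects of the heart which are annihilated by $\z_+$.

The space $\Ext^\bullet(\delta,\cA)$, taken in the derived category of $\Gr$, is an algebra. The product of $x$ and $y$ is $\mathrm{mult}\circ(x\star\mathrm{id}_\cA)\circ y$.

\begin{theorem}[{\cite[Theorem 7.3.1]{ABG}}]\label{ABG}
The graded algebra $\Ext^\bullet(\delta,\cA)$ is isomorphic to $\C[\cN]$, with the linear functions placed in degree two.
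\end{theorem}

We can now prove the conjecture of \cite{CCG} for $T[U(N)]$.

\begin{theorem}\label{coulomb}
For every $N\ge2$ we have $\cV_N\text{\rm-mod}\simeq\Hecke(\Gr)$, and there is an isomorphism of graded algebras
$$\Ext^\bullet_{\cV_N\text{\rm-mod}}(\cV_N,\cV_N)\cong\C[\cN],$$
where the linear functions have degree two. Thus the self-extension algebra of the vacuum module is the coordinate ring of the Coulomb branch of $T[U(N)]$.
\end{theorem}
{\em Proof.} Theorems \ref{equiv} and \ref{RY} give the equivalence, and it sends $\cV_N$ to $\cA$. The forgetful functor from $\Hecke(\Gr)$ to $D$--modules is exact, and it has the left adjoint $\mathcal F\mapsto\mathcal F\star\cA$. This adjoint is exact, because convolution with each $\mathcal S_Z$ is exact (cf. \cite{FG2}). Hence the forgetful functor preserves injective objects, and
$$\Ext^\bullet_{\Hecke(\Gr)}(\cA,\cA)\cong\Ext^\bullet_{D\text{-mod}(\Gr)}(\delta,\cA).$$
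The right hand side is the value at $\cA$ of the derived functor of sections supported at the base point. So it is the $!$--stalk of $\cA$, which is the space in Theorem \ref{ABG}.

Under the adjunction, a class $x$ on the right corresponds to $\mathrm{mult}\circ(x\star\mathrm{id}_\cA)$ on the left. The Yoneda product therefore corresponds to the product defined above, and Theorem \ref{ABG} gives the isomorphism. Finally, $\cN$ is the Coulomb branch of our quiver by \cite{BFN}. \qed

\begin{remark}
If modules are required to be graded by parity and morphisms to be even, the category becomes the sum of two copies of $\Lc\text{\rm-mod}$. The algebra in Theorem \ref{coulomb} does not change.
\end{remark}

\end{document}
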